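# Generic filamentation of planar vortex patches

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth simply connected Euler vortex patch in the plane has perimeter growing at least linearly in time whenever its moment of inertia is large compared with its energy. No symmetry and no proximity to a steady state are assumed. Consequently, linear growth holds on an open dense set of patches in the $L^1$ topology. We also prove linear growth for the Kelvin waves $r^2<1+2\varepsilon\cos m\theta$ of arbitrarily small amplitude, once $m\varepsilon$ exceeds a constant. For the quasi-geostrophic shallow-water equations, linear growth is $L^1$-generic near the Rankine vortex, for every Rossby radius.

## 1. Introduction

A *patch* is a bounded domain $D\subset\mathbb R^2=\mathbb C$ whose boundary is one $C^\infty$ Jordan curve. Under the Euler equations it evolves into $D_t=\Phi_t(D)$, where $\Phi_t$ is the area-preserving flow of
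$$u(t)=K*\mathbf 1_{D_t},\qquad K(z)=\frac{z^\perp}{2\pi|z|^2}.$$
The solution is global [Y] and its boundary stays smooth [Ch, BC]. In the quasi-geostrophic shallow-water equations $(\mathrm{QGSW})_\lambda$, the kernel is $\lambda|z|\mathsf K_1(\lambda|z|)K(z)$. Here $\mathsf I_j,\mathsf K_j$ denote modified Bessel functions.

Let $P(t)$ be the length of $\partial D_t$. We say that $D$ **filaments** if
$$\liminf_{|t|\to\infty}P(t)/|t|>0 .$$

### Previous results

KAM theory produces patches that never filament: near the disc for QGSW (Hmidi–Roulley [HR]) and near Kirchhoff ellipses for Euler (Berti–Hassainia–Masmoudi [BHM]). Hmidi and Roulley remark that filamentation and growth of the boundary length may occur where their construction fails. Computations suggest that filamentation is typical [Dr].

Rigorous results on growth concern special examples.

- Choi–Jeong [CJ] obtained perimeter growth, and Fan–Guo–Luo [FGL] large diameter growth, over finite times.
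- Elgindi–Jeong [EJ] obtained spiral formation for patches with corners.
- Drivas–Elgindi–Jeong [DEJ] obtained linear perimeter growth for a patch with several components.
- The best previous result is due to Brownfield [Br], who constructed a simply connected patch with linear growth. It is a disc with three long thin arms. His method uses rotational symmetry, a large moment of inertia, and energy close to that of the disc.

### New results

The area, the centroid $\bar x$, and the quantities
$$I(D)=\int_D|x-\bar x|^2dx,\qquad E(D)=\iint_{D\times D}\log|x-y|\,dx\,dy$$
are conserved by the Euler flow. Dilations map solutions to solutions, so we may normalize the area. If $|D|=1$, then $E\ge-\pi/2$.

**Theorem 1 (a global criterion).** *There are universal constants $C_0,c>0$ such that every patch of area $1$ with*
$$\log I\ \ge\ C_0\,(E+3)\tag{1.1}$$
*filaments under the Euler flow. More precisely, $P(t)\ge c|t|/I-I-P(0)$ for all $t$.*

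The form of (1.1) is optimal up to the value of $C_0$: long Kirchhoff ellipses rotate rigidly and have $\log I=2E+O(1)$.

**Theorem 2 (filamentation is generic).** *Let $0\le p<2$, and give the patches of area $1$ the metric $\int_{D\triangle D'}(1+|x|)^p\,dx$. The patches that filament under the Euler flow contain an open dense set.*

Thus all rotating, periodic and quasi-periodic patches together form a nowhere dense set. Density in Theorem 2 is obtained by attaching a thin tail. The next theorem shows that filaments also develop without one.

**Theorem 3 (steep Kelvin waves filament).** *Let $\varphi\not\equiv0$ be smooth, $2\pi$-periodic and of mean zero. There are $c,C>0$, depending only on $\varphi$, with the following property. If $0<\varepsilon\le c$ and $m\ge C/\varepsilon$ is an integer, then the Euler evolution of*
$$D=\{re^{i\theta}:\ r^2<1+2\varepsilon\varphi(m\theta)\}$$
*satisfies $P(t)\ge c\,m\varepsilon|t|$ for all $|t|\ge C$.*

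Taking $\varphi=\cos$ and $m=\lceil C/\varepsilon\rceil$ gives real-analytic star-shaped perturbations of the disc that filament. They are arbitrarily small in $C^\alpha$ for every $\alpha<1$.

**Theorem 4 (shallow water).** *Let $B$ be the unit disc. For every $\lambda>0$ there are $\delta,I_0>0$ such that every patch with $|D|=\pi$, $|D\triangle B|<\delta$ and $I(D)>I_0$ filaments under $(\mathrm{QGSW})_\lambda$. These patches are $L^1$-open and dense among the patches with $|D|=\pi$ and $|D\triangle B|<\delta$.*

In particular, every sufficiently small quasi-periodic patch of [HR] is an $L^1$-limit of filamenting patches. We do not prove filamentation for $C^1$-small perturbations of the disc, for either equation.

### Method

We scatter a Poisson cloud of passive particles, called *pegs*, outside the patch. A topological twist number compares two rotations: that of the nearest peg about a particle of the patch, and that of the outermost part of the patch. Their difference is bounded in terms of the perimeter. In Theorem 1, the mean of the first rotation rate is essentially the kinetic energy of the exterior fluid. The second is controlled by a new displacement bound valid for every fluid particle.

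The twist number is a variant of the fractional Dehn twist coefficient, as in [HKM]. Averaging braid invariants over particles follows Fathi and Gambaudo–Ghys [GG], and tracers are used as obstacles in [GTF]. The idea that a large moment of inertia keeps a distant barrier in place is due to [Br], and Lemma 2(ii) is related to his "bucket" argument. The symmetrization of $K$ is classical; see [ISG]. We do not use the twisting estimates of [DEJ].

**Conventions.** We write $B_r=B(0,r)$, and $[f]_J$ for the increment of $f$ over an interval $J$. Constants $c,C$ and $O(1)$ terms are universal unless stated otherwise. A reflection reverses time, so we treat only $t\ge0$.

We use the standard bound $\|K*f\|_\infty\le C(\|f\|_1\|f\|_\infty)^{1/2}$, which also holds for the QGSW kernel. In both models $u$ is bounded, log-Lipschitz, and uniformly continuous on $[0,T]\times\mathbb R^2$. We may assume that $P(T)$ is finite, since otherwise there is nothing to prove.

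## 2. The twist number

In this section $\Phi_t$, $0\le t\le T$, is any isotopy of the plane with $\Phi_0=\mathrm{id}$ and $C^1$ trajectories. We assume that the angle swept by a distant trajectory converges, uniformly in $t$:
$$\arg\Phi_t(z)-\arg z\to\beta(t)\qquad(z\to\infty).$$
For a bounded velocity field, $\beta=0$.

Fix a patch $D$, a point $x\in D$, and a finite set $Y\subset\mathbb C\setminus\overline D$ of at least two pegs. Write $x_t,Y_t,D_t$ for their images under $\Phi_t$.

A path $\Gamma:[0,1)\to\mathbb C\setminus Y_t$ is *admissible at time $t$* if it starts at $x_t$, never returns to $x_t$, and either tends to a peg or tends to $\infty$ with $\arg(\Gamma-x_t)$ convergent.

Let $\Pi:\mathbb D\to\mathbb C\setminus Y$ be a holomorphic universal covering with $\Pi(0)=x$, and put
$$F_t=\Phi_t\circ\Pi-x_t .$$
Near $0$, the map $F_t$ is an orientation-preserving homeomorphism fixing $0$. On a small punctured disc, $\arg(F_0(\zeta)/\zeta)$ has a continuous branch. Fix one and continue it in $t$.

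For admissible $\Gamma$, let $\zeta(\sigma)$ be the lift of $\Phi_t^{-1}\Gamma(\sigma)$ with $\zeta(0)=0$. The path enters a cusp of $\mathbb C\setminus Y$, so its lift converges to a point of $\partial\mathbb D$. Continue the chosen branch along the lift and define
$$w_t(\Gamma)=\lim_{\sigma\to1}\ \arg\frac{F_t(\zeta(\sigma))}{\zeta(\sigma)} .$$

**Lemma 1.**

(a) *If an admissible path to $\infty$ is transported by the isotopy during $J$, then $w$ changes by $[\beta]_J$. Along a continuous family of admissible paths ending at one moving peg $y_t$, it changes by $[\arg(y_t-x_t)]_J$.*

(b) *The number $w_t(\Gamma)$ is unchanged if a compact portion of $\Gamma$ is deformed in $\mathbb C\setminus(Y_t\cup\{x_t\})$ with fixed endpoints. It is also unchanged if an initial portion is replaced by another with the same endpoint, provided both lie in a simply connected open set $U$ disjoint from $Y_t$.*

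(c) *Let $\Gamma$ be a simple admissible path to $\infty$. Let $\Gamma'$ be admissible and meet $\Gamma$ at $n<\infty$ positive parameter values. If $\Gamma'$ also goes to $\infty$, or if $\Gamma$ is a straight ray, then*
$$|w_t(\Gamma)-w_t(\Gamma')|\le4\pi(n+1).$$

*Proof.* (a) In the first case the lift $\zeta$ does not change. In the second, the tails of all the lifts lie in one horodisc, which can be taken arbitrarily small. In both cases only the limit of $\arg F_t$ changes, and it changes by the stated amount.

(b) The first assertion follows by lifting the deformation. For the second, let $\widetilde U$ be the component of $F_t^{-1}(U-x_t)$ containing $0$. It is mapped homeomorphically onto $U-x_t$. The fundamental group of $\widetilde U\setminus\{0\}$ is generated by a small loop, so $\arg(F_t/\zeta)$ is single-valued there.

(c) Consider the logarithmic covers of $\mathbb D\setminus\{0\}$ and of $\mathbb C\setminus\{x_t\}$. In each, $\Gamma$ gives a family of disjoint curves, indexed by $\mathbb Z$, which cuts the cover into strips. Consecutive curves have limiting arguments differing by $2\pi$.

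Near $0$, our branch of $\arg(F_t/\zeta)$ identifies the two covers and commutes with the deck translations. So we may index the curves compatibly and choose corresponding lifts of $\Gamma'$ that start between curves $0$ and $1$. Each of these lifts passes to an adjacent strip at most $n$ times. Hence, in each cover, its limiting argument is within $2\pi(n+1)$ of that of curve $0$. Subtracting gives the claim. ∎

We now define two twists.

The **inner twist** $a(t)$ is $w_t$ of a ray from $x_t$ containing no peg. By (c), any other straight admissible path gives the same value to within $4\pi$.

For a peg-free ray $x_t+\mathbb R_+e$, let $z_e$ be its last point in $\overline{D_t}$, and let $\ell_e$ be the half-line beyond $z_e$. Let $\Gamma_e$ consist of a path in $\overline{D_t}$ from $x_t$ to $z_e$, followed by $\ell_e$. The **outer twist** is $b(t)=w_t(\Gamma_e)$.

Since $\overline{D_t}$ has a simply connected peg-free neighbourhood, (b) shows that the path inside $\overline{D_t}$ is irrelevant. This is where we use that the patch is simply connected. For two directions, these paths can be chosen simple and meeting only at $x_t$. So the choice of $e$ changes $b(t)$ by at most $4\pi$.

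Put $s(t)=\operatorname{dist}(x_t,Y_t)$.

**Lemma 2.** *Let $J=[t_1,t_2]$.*

(i) *We have $|a(t)-b(t)|\le C(1+P(t)/s(t))$. If the convex hull of $\overline{D_t}$ contains no peg, then $|a(t)-b(t)|\le C$.*

(ii) *Suppose some $\ell_e$ at time $t_1$ is carried, at time $t_2$, into an open half-plane whose boundary contains $x_{t_2}$. Then $[b]_J=[\beta]_J+O(1)$. This holds if no particle moves more than $\operatorname{diam}(D_{t_1})/10$.*

(iii) *Suppose a peg $y_t$ is visible throughout $J$, meaning that the segment $[x_t,y_t]$ contains no other peg. Then $[a]_J=[\arg(y_t-x_t)]_J+O(1)$.*

(iv) *If no point of $\overline B(x_{t_1},s(t_1))$ moves more than $s(t_1)/20$ during $J$, then $[a]_J=O(1)$.*

*Proof.* (i) Suppose $\arg(\Gamma-x_t)$ has total variation $V$. By Banach's indicatrix formula, some peg-free ray meets $\Gamma$ at most $V/2\pi$ times. Thus $|w_t(\Gamma)-a(t)|\le8\pi+2V$.

Choose $\Gamma_e$ to be the simple path that follows the ray to its first boundary point, follows $\partial D_t$ to $z_e$, and continues along $\ell_e$. Consider those of its passages through $B(x_t,s/2)$ that meet $B(x_t,s/4)$. Replace the first by a radius. Every other one is a simple crosscut avoiding $x_t$, so it can be deformed to a circular arc of angle at most $2\pi$. By Lemma 1(b), these operations preserve $w_t$.

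With at most one exception, those crosscuts are boundary arcs of length at least $s/2$. The rest of the path stays at distance at least $s/4$ from $x_t$. The modified path therefore has
$$V\le4P/s+2\pi(1+2P/s).$$
This proves the first assertion. For the second, Lemma 1(b) allows us to replace $\Gamma_e$ by the whole ray.

(ii) The image of $\Gamma_e$ is a path in $\overline{D_{t_2}}$ followed by a simple exterior arc in the half-plane. Choose a peg-free ray from $x_{t_2}$, with direction $e'$, outside that half-plane. By Lemma 1(b), we may modify the image of $\Gamma_e$ and the new path $\Gamma_{e'}$ inside $\overline{D_{t_2}}$ so that they are simple and meet only at $x_{t_2}$. Now apply Lemma 1(a) and (c).

For the last assertion, let $d=\operatorname{diam}D_{t_1}$ and choose $e$ with $|z_e-x_{t_1}|>d/3$. Every point $z$ of the image of $\ell_e$ then satisfies $(z-x_{t_2})\cdot e>d/3-d/5>0$.

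(iii) Apply Lemma 1(a) to the segments $[x_t,y_t]$.

(iv) Let $s=s(t_1)$. Transport the segment from $x_{t_1}$ to a nearest peg, and let $e$ be its initial direction. By Lemma 1(a), the image has twist $a(t_1)+O(1)$. Its first half lies in the peg-free disc $B(x_{t_2},0.9s)$ and can be straightened. The resulting path lies in $\{(z-x_{t_2})\cdot e>0\}$ apart from its initial point. So it misses some peg-free ray, and Lemma 1(c) applies. ∎

Let $\varpi_t(x,y)$ denote the rate of change of $\arg(y-x)$ for particles located at $x$ and $y$ at time $t$. Let $y(t)$ be a peg nearest to the origin.

Divide $J$ into $n$ equal closed steps. Call a step *good* if a single peg is the unique nearest one and is visible throughout that step. Let $N(J)$ be the lower limit, as $n\to\infty$, of the number of bad steps.

**Lemma 3.** $\displaystyle [a]_J=\int_J\varpi_t(x_t,y(t))\,dt+O(1+N(J)).$

*Proof.* Apply Lemma 2(iii) to each maximal run of good steps. For large $n$, Lemma 2(iv) applies to every bad step, and the integral over each step is at most $1$ in absolute value. ∎

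**Random pegs.** From now on $Y$ is a Poisson process of intensity $\kappa$ on $\mathbb C\setminus\overline D$, and the isotopy preserves area. Then $Y_t$ is a Poisson process of the same intensity outside $\overline{D_t}$. Since $\mathbb P(s(t)<r)\le\kappa\pi r^2$,
$$\mathbb E\,s(t)^{-q}\le C_q\,\kappa^{q/2}\qquad(0<q<2).\tag{2.1}$$

For each sample, we apply the lemmas to the finitely many pegs in a sufficiently large disc. The disc is chosen so that the discarded pegs are never nearest pegs and never enter the bounded regions under consideration during $[0,T]$. We take expectations only after eliminating $a$ and $b$, so their measurability is not needed.

## 3. Every particle moves slowly on large scales

In Sections 3 and 4, $D$ has area $1$ and centroid $0$, and satisfies (1.1) with $C_0$ sufficiently large. The other constants do not depend on $C_0$. Put $L=E+3>1$.

We have $\iint_{D_t\times D_t}\log_+|x-y|\le E+\pi/2\le L$. So at each time there is a point $p$ with
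$$|D_t\setminus B(p,r)|\le L/\log r\qquad\text{for all }r>1.\tag{3.1}$$

**Lemma 4.** *There is a universal $c_1\in(0,1)$ such that, for every $d\ge\sqrt I$, every fluid particle moves at most $d/25$ in any time interval of length at most $c_1d^2/L$.*

*Proof.* **Concentration.** Let $\mu=|D_t\setminus B(p,\sqrt d)|$. Then $\mu\le2L/\log d\le4/C_0$. Since the centroid is $0$, Cauchy–Schwarz gives
$$(1-\mu)|p|\le\sqrt d+\sqrt{\mu I}\le\sqrt d+\sqrt\mu\,d .$$
For large $C_0$ this gives $B(p,\sqrt d)\subset B_{d/200}$. Hence
$$|D_t\setminus B_{d/200}|\le2L/\log d\qquad\text{for all }t.\tag{3.2}$$

**A moving barrier.** Fix a unit vector $e$. Put $k(\xi)=(d^{-1}+|\xi|)^{-1}$ and $G(\xi)=\int_0^\xi k$, and define
$$M(\xi,t)=\int_{D_t}G(\xi-y\cdot e)\,dy,\qquad V=\partial_\xi M=\int_{D_t}k(\xi-y\cdot e)\,dy .$$
Splitting the Biot–Savart integral at distance $1/d$ gives
$$|u(t,z)|\le d^{-1}+V(z\cdot e,t).\tag{3.3}$$
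The kernel $K$ is odd, and $|k(\xi)-k(\xi')|\le|\xi-\xi'|\,k(\xi)k(\xi')$. Therefore
$$|\partial_tM|=\frac12\left|\iint_{D_t\times D_t}\big(k(\xi-y\cdot e)-k(\xi-y'\cdot e)\big)\,K(y-y')\cdot e\,dy\,dy'\right|\le\frac{V^2}{4\pi}.$$

Let $\xi(t)$ solve $\dot\xi=d^{-1}+V(\xi,t)$ with $\xi(t_0)=\xi_0\ge d/100$. The right side is Lipschitz in $\xi$. By (3.3), a particle with $z_{t_0}\cdot e\le\xi_0$ satisfies $z_t\cdot e\le\xi(t)$ at all later times. Moreover,
$$\frac d{dt}M(\xi(t),t)\ge\tfrac12V^2.\tag{3.4}$$

Suppose $\xi(t_1)=\xi_0+d/100$, where $\tau=t_1-t_0\le c_1d^2/L$. We estimate the increase of $M$ particle by particle.

If a particle lies in $B_{d/200}$ at both times, the argument of $G$ is positive and increases by a factor of at most $5$. Thus $G$ increases by at most $\log5$.

By (3.2), the remaining particles have area at most $4L/\log d$. For them the argument increases by at most $Cd^2$, so $G$ increases by at most $C\log d$.

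Hence $M$ increases by at most $CL$. By (3.4) and Cauchy–Schwarz,
$$\frac d{100}\le\frac\tau d+(CL\tau)^{1/2}\le\big(c_1+\sqrt{Cc_1}\big)d .$$
This is impossible if $c_1$ is small.

**Conclusion.** The same argument works backward in time. So, for any two positions $z,z'$ of one particle during the time interval and every unit vector $e$,
$$z'\cdot e\le(z\cdot e)_++d/50,\qquad -z\cdot e\le(-z'\cdot e)_++d/50 .$$
Take $e$ in the direction of $z'-z$. If $z\cdot e\ge0$, use the first inequality. If $z'\cdot e\le0$, use the second. Otherwise add them. In each case $|z'-z|\le d/25$. ∎

## 4. Proof of Theorem 1

Take $\kappa=I^{-2}$, and choose $x$ uniformly in $D$, independently of $Y$. The expectation $\mathbb E$ is over both.

Partition $[0,T]$ into intervals $J_n=[t_n,t_{n+1}]$ of length $c_1d_n^2/L$, where $d_n=\operatorname{diam}D_{t_n}\ge\sqrt I$. The last interval may be shorter. Let $A_n$ be the event that $Y_{t_n}$ meets $B_{3d_n}$. By Lemma 4, throughout $J_n$:

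- $\overline{D_t}\subset B_{1.1d_n}$;
- off $A_n$, there is no peg in $B_{2d_n}$;
- on $A_n$, there is a peg in $B_{4d_n}$.

Also $[b]_{J_n}=O(1)$, by Lemma 2(ii).

Put $\gamma_n=a(t_n)-b(t_n)$ if the convex hull of $\overline{D_{t_n}}$ contains a peg, and $\gamma_n=0$ otherwise. By Lemma 2(i), $\gamma_n=a(t_n)-b(t_n)+O(1)$ in both cases. Off $A_n$ we have $\gamma_n=\gamma_{n+1}=0$. Lemma 3 therefore gives
$$\mathbf 1_{A_n}\int_{J_n}\varpi_t(x_t,y(t))\,dt\le\gamma_{n+1}-\gamma_n+C\big(\mathbf 1_{A_n}+N(J_n)\big).$$
Sum over $n$, apply Lemma 2(i) at times $0$ and $T$, and take expectations using (2.1):
$$\sum_n\int_{J_n}\mathbb E[\mathbf 1_{A_n}\varpi_t]\,dt\le C\sum_n\big(\mathbb P(A_n)+\mathbb EN(J_n)\big)+C+C\sqrt\kappa\,\big(P(0)+P(T)\big).\tag{4.1}$$
Since $\mathbb P(A_n)\le\min(1,9\pi\kappa d_n^2)$,
$$\sum_n\mathbb P(A_n)\le1+C\kappa LT.\tag{4.2}$$

### Bad steps

We claim that
$$\mathbb EN(J_n)\le C\kappa|J_n|.\tag{4.3}$$
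Consider a step $[t,t+h]$. A particle at $y$ moves at most $\delta(y)=h(|u(t,y)|+o(1))$, uniformly in $t$ and $y$ as $h\to0$. The step can be bad in two ways.

*The nearest peg $y$ does not remain uniquely nearest.* Then, at time $t$, another peg $y'$ satisfies
$$0\le|y'|-|y|\le2\max(\delta(y),\delta(y')).$$
The disc $B_{|y|}$ is empty with probability at most $e^{1-\kappa\pi|y|^2}$. Use Mecke's formula for pairs of Poisson points, integrating first in the variable with the smaller $\delta$. The probability of this event is at most
$$C\kappa^2h\int e^{-\kappa|y|^2}|y|\,|u(t,y)|\,dy+o(h)\le C\kappa h+o(h).$$
The last inequality follows from $\int_{B_r}|u|\le\int_{B_r}|K|=r$.

*The peg $y$ remains uniquely nearest, but another peg $y'$ meets the segment $[x,y]$.* At that moment $|y|<|x|$, by convexity. So at time $t$ we have $|y|\le|x_t|+Ch$, and $y'$ lies within $Ch$ of $[x_t,y]$.

For fixed $x$, the first condition has probability at most
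$$\min\big(1,\kappa\pi(|x_t|+Ch)^2\big)\le C\sqrt\kappa\,(|x_t|+h).$$
Given $y$, the second has probability at most $C\kappa h(|x_t|+h)$. Averaging the product over $x$ gives $C\kappa^{3/2}Ih+o(h)=C\kappa h+o(h)$.

Summing over the steps and applying Fatou's lemma proves (4.3).

### The mean rotation

Fix $t\in J_n$ and write $d=d_n$. On $A_n$, the nearest peg has a subprobability density $\kappa W(y)\mathbf 1_{D_t^c}(y)$, which does not depend on $x$. By Mecke's formula, $0\le W\le1$. We have $W=0$ outside $B_{4d}$. A peg in $B_{2d}$ forces $A_n$, so
$$W(y)=\exp\big(-\kappa|B_{|y|}\setminus D_t|\big)\qquad(y\in B_{2d}).$$
We use this formula to define $W$ on $D_t$ as well.

Since $\varpi_t(x,y)=2\pi K(y-x)\cdot(u(y)-u(x))$, integrating over $x\in D_t$ gives
$$\mathbb E[\mathbf 1_{A_n}\varpi_t]=2\pi\kappa\left(\int_{D_t^c}W|u|^2+\int_{D_t}u\cdot K*(W\mathbf 1_{D_t^c})\right).\tag{4.4}$$

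*The second integral is $O(1)$.* Write $K*(W\mathbf 1_{D_t^c})=K*W-K*(W\mathbf 1_{D_t})$. The last field is bounded by a universal constant.

The field $K*W$ is Lipschitz on $B_{1.1d}$ with a universal constant. Indeed, $W\mathbf 1_{B_{2d}}$ is radial, so it generates a field $\Omega(r)z^\perp$ with $|\Omega|\le\frac12$ and $|r\Omega'|\le1$. The rest of $W$ is supported in $2d\le|y|\le4d$ and contributes at most $Cd^{-2}|B_{4d}|$ to the gradient.

Finally, for any Lipschitz field $X$,
$$\left|\int_{D_t}u\cdot X\right|=\frac12\left|\iint_{D_t\times D_t}K(x-x')\cdot(X(x)-X(x'))\right|\le\frac{\operatorname{Lip}X}{4\pi}.$$

*The first integral is large.* By (3.1), the circulation of $u$ around $\partial B(p,r)$ is at least $\frac12$ when $r\ge e^{2L}$. For such $r$,
$$\int_{\partial B(p,r)}|u|^2\ge\frac1{8\pi r}.$$
Chebyshev's inequality gives $|p|\le e^{2L}+\sqrt{2I}$, and (1.1) gives $e^{2L}\le\sqrt I/20$. Hence $B(p,\sqrt I/2)\subset B_{2\sqrt I}\subset B_{2d}$. On this disc $W\ge e^{-4\pi/I}\ge\frac12$. Since $\int_{D_t}|u|^2\le C$,
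$$\int_{D_t^c}W|u|^2\ge\frac1{16\pi}\left(\log\frac{\sqrt I}2-2L\right)-C.\tag{4.5}$$

Combining (4.1)–(4.5), we obtain
$$\kappa T\,(c\log I-CL)\le C+C\sqrt\kappa\,\big(P(0)+P(T)\big).$$
For $C_0$ large, $c\log I-CL\ge1$. Since $\sqrt\kappa=1/I$, this gives $cT/I\le I+P(0)+P(T)$. ∎

## 5. Proof of Theorem 2

Let $\mathcal G$ be the set of patches of area $1$ satisfying (1.1) strictly.

**Openness.** Let $D\in\mathcal G$ and $|D_k\triangle D|\to0$. Since $2I=\iint|x-y|^2$, we have $\liminf I(D_k)\ge I(D)>1$.

The set $D_k^2\setminus(D_k\cap D)^2$ has measure $\nu_k\to0$. Jensen's inequality on this set gives
$$E(D_k)\le E(D)+o(1)+\frac{\nu_k}2\log\frac{2I(D_k)}{\nu_k}.$$
Thus
$$\log I(D_k)-C_0E(D_k)\ge(1-o(1))\log I(D_k)-C_0E(D)-o(1),$$
and $D_k\in\mathcal G$ for large $k$.

**Density.** Choose $q\in(p,2)$. At an outermost point of a given patch, attach a straight finger of length $\ell$ and area $\ell^{-q}$, with smoothed corners. Then dilate to restore the area. As $\ell\to\infty$, the new patches converge to the given one in the stated metric. Their values of $E$ stay bounded above, while $I\ge c\ell^{2-q}\to\infty$. They therefore belong to $\mathcal G$ for large $\ell$. ∎

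## 6. Proof of Theorem 3

In this section constants may depend on $\varphi$. The set $D_t$ has area $\pi$ and is $m$-fold symmetric. We may assume $m\ge3$ and $m\varepsilon\ge1$. Put
$$R(t)=\sup_{z\in D_t}|z|,\qquad\Omega(r)=\Omega_t(r)=\frac{|D_t\cap B_r|}{2\pi r^2}.$$
Note that $|r\Omega'(r)|\le1$.

### Step 1. The velocity

We claim that
$$u=\Omega(r)z^\perp+\tilde u,\qquad|\tilde u|\le Cr/m,\qquad r=|z|.\tag{6.1}$$
In complex notation, symmetry gives
$$2\pi i\,z\,\overline{u(z)}=\int_{D_t}\frac{dy}{1-y/z}=\int_{D_t}\frac{dy}{1-(y/z)^m},$$
where $dy$ is area measure. Subtract $|D_t\cap B_r|$ and substitute $\eta=(y/z)^m$. This gives
$$2\pi r|\tilde u|\le\frac{r^2}m\int_{\mathbb C}\frac{\min(1,|\eta|)}{|1-\eta|}\,|\eta|^{2/m-2}\,d\eta\le\frac{Cr^2}m .$$

### Step 2. The crests persist

We claim that
$$R(t)\ge1+c\varepsilon\qquad\text{for all }t.\tag{6.2}$$
Put $\Delta(r)=|B\cap B_r|-|D_t\cap B_r|\ge0$. Conservation of $I$ gives
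$$2\int_0^\infty r\Delta\,dr=I(D)-I(B)=\varepsilon^2\int_0^{2\pi}\varphi^2.\tag{6.3}$$
The function $\Delta$ is nondecreasing on $[0,1]$ and nonincreasing afterwards. In particular,
$$|B_{1/2}\setminus D_t|=\Delta(\tfrac12)\le C\varepsilon^2.\tag{6.4}$$

Let $u_*$ be the velocity of the disc, so that $2|u_*|=\min(r,1/r)$. Expanding $E$ about the disc and integrating by parts gives
$$E(D)-E(B)=2\pi\int_0^\infty\min(r,1/r)\,\Delta\,dr-2\pi\|u-u_*\|_2^2 .$$
Split $u-u_*$ into its angular average and $\tilde u$, and use (6.3). It follows that
$$Q=\int_1^\infty\Big(r-\frac1r\Big)\Delta\,dr+\int_0^\infty\frac{\Delta^2}{2\pi r}\,dr+\|\tilde u\|_2^2$$
is conserved. Initially $\Delta\ge c\varepsilon$ on $[1,1+c\varepsilon]$, so $Q\ge c\varepsilon^3$.

Suppose $R(t)\le1+\nu\varepsilon$ with $0<\nu\le1$. Then $\Delta\le C\nu\varepsilon$ and $|D_t\triangle B|\le C\nu\varepsilon$. We bound the three terms of $Q$.

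The first is at most $C\nu\varepsilon^3$.

In the second, the range $r\ge\frac12$ contributes at most $C\nu\varepsilon^3$, by (6.3). For $r<\frac12$ we have $\Delta\le\min(\pi r^2,C\varepsilon^2)$, so this range contributes at most $C\varepsilon^{7/2}$.

For the third, let $f=\mathbf 1_{D_t}-\mathbf 1_B$, and let $\tilde\psi$ be the nonradial part of the stream function. Its angular frequencies are nonzero multiples of $m$. Therefore
$$\|\tilde u\|_2^2=-\int f\tilde\psi\le\|rf\|_2\,\|\tilde\psi/r\|_2\le m^{-1}\|rf\|_2\,\|\tilde u\|_2 .$$
Thus $\|\tilde u\|_2^2\le C\nu\varepsilon/m^2\le C\nu\varepsilon^3$.

Altogether $Q\le C(\nu+\sqrt\varepsilon)\varepsilon^3$. This contradicts $Q\ge c\varepsilon^3$ when $\nu$ and $\varepsilon$ are small, which proves (6.2).

### Step 3. An auxiliary flow

Replace $u$ by
$$v=\Omega\big(\min(r,R(t))\big)z^\perp+\tilde u .$$
This field is divergence-free, and $v-u$ is Lipschitz and vanishes on $\overline{D_t}$. So the flow of $v$ still carries $D$ to $D_t$.

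Under the map $re^{i\theta}\mapsto re^{im\theta}$, this flow descends to an area-preserving isotopy fixing $0$. The image $D'_t$ of $D_t$ is a Jordan domain containing $0$. Its perimeter is at most $P(t)$, and $|D'_t\cap B_r|=|D_t\cap B_r|$. In the new polar coordinates $(r,\vartheta)$, (6.1) gives
$$\Big|\frac d{dt}\log r\Big|\le\frac Cm,\qquad\dot\vartheta=m\,\Omega(\min(r,R))+O(1),\qquad\dot\beta=m\,\Omega(R).\tag{6.5}$$
We apply Section 2 to this isotopy, with $x=0$ and $1\le\kappa\le m$.

At any time, choose $e$ with $|z_e|\ge R\exp(-1/m)$. For one unit of time, every point of the transported half-line $\ell_e$ has $r\ge R(t)\exp(-C/m)$, and hence $\dot\vartheta=\dot\beta+O(1)$. So Lemma 2(ii) applies on all intervals of a small universal length, and
$$[b]_{[0,T]}=\beta(T)+O(1+T).$$

The nearest peg is always visible from $0$. The variable $|B_{s(t)}\setminus D'_t|$ is exponentially distributed with parameter $\kappa$, so $\mathbb Es^2\le2$. A bad step of length $h$ requires a second peg with $s\le|y'|\le s\exp(Ch/m)$. This has probability at most $C\kappa h/m$. Thus $\mathbb EN([0,T])\le CT$. Also, by (6.4),
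$$\mathbb E\,s^{-1}\le2+\kappa\int_{B_{1/2}\setminus D'_t}\frac{dy}{|y|}\le C(1+\kappa\varepsilon).$$

For $\alpha>0$ define
$$r_\alpha=\inf\{r:|B_r\setminus D_t|>\alpha\},\qquad Z_t(\alpha)=\Omega(\min(r_\alpha,R))-\Omega(R).$$
Lemmas 2(i) and 3, together with (6.5), now give
$$m\left|\int_0^T\!\!\int_0^\infty Z_t(\alpha)\,\kappa e^{-\kappa\alpha}\,d\alpha\,dt\right|\le C(1+T)+C(1+\kappa\varepsilon)\big(P(0)+P(T)\big).\tag{6.6}$$

### Step 4. Two intensities

Since $\Omega(r)=1/(2r^2)$ for $r\ge R$, the bounds (6.2) and (6.4) imply
$$Z_t(\alpha)\ge\frac12-\frac\alpha{2\pi r_\alpha^2}-\frac1{2R^2}\ge c_2\varepsilon-\alpha-\tfrac12\mathbf 1_{\{\alpha\le C\varepsilon^2\}}$$
for some $c_2>0$. The last term accounts for exterior fluid that may have reached $B_{1/2}$. We suppress it by combining two intensities. The function
$$\rho(\alpha)=2\cdot\kappa e^{-\kappa\alpha}-2\kappa e^{-2\kappa\alpha}$$
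is a probability density with mean $3/(2\kappa)$, and $\rho(\alpha)\le2\kappa^2\alpha$. With $\kappa=6/(c_2\varepsilon)$ and $\varepsilon$ small,
$$\int_0^\infty Z_t\,\rho\,d\alpha\ge c_2\varepsilon-\frac3{2\kappa}-C\kappa^2\varepsilon^4\ge\frac{c_2\varepsilon}2 .$$

If $m\varepsilon$ is large, (6.6) applies to both $\kappa$ and $2\kappa$. It follows that
$$c\,m\varepsilon T\le1+T+P(0)+P(T).$$
Since $P(0)\le Cm\varepsilon$, the theorem follows for $m\varepsilon$ and $T$ sufficiently large. ∎

## 7. Proof of Theorem 4

The QGSW flow conserves area, the centroid, $I$, and the energy
$$H(D)=\iint_{D\times D}\mathsf K_0(\lambda|x-y|)\,dx\,dy .$$
The energy is $L^1$-continuous because $\mathsf K_0(\lambda|\cdot|)$ is integrable. The velocity of the disc is $u_*=\Omega_*(r)z^\perp$, where
$$\Omega_*(r)=\mathsf I_1(\lambda)\mathsf K_1(\lambda r)/r>0\qquad(r\ge1).$$
The condition $I>I_0$ is open and dense by the arguments of Section 5. It remains to prove filamentation.

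### Step 1. Stability

We claim that, given $\tau,\eta>0$, the following holds for sufficiently small $\delta$. For every $t_0$ there is a point $p$ such that
$$|D_t\triangle B(p,1)|+\|u(t)-u_*(\cdot-p)\|_\infty\le\eta\qquad(t_0\le t\le t_0+\tau).\tag{7.1}$$

Let $S_k$ be sets of area $\pi$ with $H(S_k)\to H(B)$. Write
$$H(S)=\int_0^\infty\lambda\mathsf K_1(\lambda r)\,j_r(S)\,dr,\qquad j_r(S)=|\{(x,y)\in S^2:|x-y|<r\}| .$$
Riesz's rearrangement inequality gives $j_r(S_k)\le j_r(B)$. Since $j_r$ is monotone in $r$, it follows that $j_r(S_k)\to\pi^2$ for every $r>2$.

After translations, therefore, $|S_k\setminus B_3|\to0$. Any weak limit $f$ of $\mathbf 1_{S_k}$ satisfies $0\le f\le1$ and $\int f=\pi$, and its support has diameter at most $2$. By the equality case of the isodiametric inequality, $f$ is the indicator of a unit disc. The convergence is then strong in $L^1$.

Conservation of $H$ thus gives points $p_t$ with $\sup_t|D_t\triangle B(p_t,1)|\to0$ as $\delta\to0$. Let $\chi(z)=\min(|z-p_{t_0}|,3)$. Then
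$$\frac d{dt}\int_{D_t}\chi=\int_{D_t}u\cdot\nabla\chi=o(1),$$
because the corresponding integral for the steady disc $B(p_t,1)$ vanishes. Hence $\int_{B(p_t,1)}\chi=\int_{B(p_{t_0},1)}\chi+o(1)$ for $0\le t-t_0\le\tau$. This forces $p_t-p_{t_0}=o(1)$, uniformly in $t_0$, and (7.1) follows.

### Step 2. Twisting

Take $\kappa=1$ and choose $x$ uniformly in $D$. Apply Lemma 2(iv) on successive intervals of length $s(t)/(20\|u\|_\infty)$, where $t$ is the starting time of the interval. Each full interval contributes at least a fixed amount to $\int dt/s$. So, for every interval $J$,
$$|[a]_J|\le C\Big(1+\int_J\frac{dt}{s(t)}\Big).\tag{7.2}$$

Let $J=[t_0,t_0+\tau]$, let $\eta\tau\le1$, and take $p$ from (7.1). Let $r_1\le r_2$ be the two smallest distances from $p$ to the pegs at time $t_0$. Call the sample *regular* if
$$|x_{t_0}-p|<1,\qquad r_1>1+3\eta\tau,\qquad r_2>r_1+3\eta\tau .$$
As $\eta\to0$ with $\tau$ fixed, the probability of being regular tends to $1$, and $\mathbb P(r_1<2)\to1-e^{-3\pi}$. Both limits are uniform in $t_0$.

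During $J$, distances to $p$ change by at most $\eta\tau$. For a regular sample, the nearest peg $y_t$ therefore stays nearest to $p$, and $|x_t-p|<|y_t-p|$. So $y_t$ is visible, and $\arg(y_t-x_t)$ stays within $\pi/2$ of $\arg(y_t-p)$. Lemma 2(iii) gives
$$[a]_J\ge c_\lambda\tau\,\mathbf 1_{\{r_1<2\}}-C,\qquad c_\lambda=\min_{[1,3]}\Omega_*>0 .$$

For irregular samples we use (7.2). By Hölder's inequality and (2.1) with $q=3/2$, the expected loss is at most $C(1+\tau)\,\mathbb P(\text{irregular})^{1/3}$.

If $I_0$ is large in terms of $\tau$, then $\operatorname{diam}D_t\ge\sqrt{I/\pi}\ge10\tau\|u\|_\infty$. Lemma 2(ii) then gives $[b]_J=O(1)$.

Thus, for small $\eta$, the increment $[a-b]_J$ is bounded below by a random variable whose mean is at least $c_\lambda\tau/2-C$. Fix $\tau$ so that this mean is at least $1$, and then fix $\eta$, $\delta$ and $I_0$.

Sum over consecutive intervals of length $\tau$. On the last, incomplete interval use (7.2) and Lemma 2(ii). Lemma 2(i) and (2.1) yield
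$$\lfloor T/\tau\rfloor\le C(1+\tau)+C\big(P(0)+P(T)\big),$$
which proves the theorem. ∎
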